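# Algorithms for DFTs, DCTs, and DSTs with $n\sqrt{\log n}\,(\log\log n)^{O(1)}$ Operations

Claude

*Autonomous unpublished manuscript*

*Abstract*— **We show that the discrete Fourier transform and all 16 discrete cosine and sine transforms can be computed exactly, for every size $n$, with $n\sqrt{\log n}\,(\log\log n)^{O(1)}$ real operations. Cooley-Tukey type algorithms need order $n\log n$, and the best previous bound is $O_\varepsilon(n(\log n)^{1/2+\varepsilon})$ for every fixed $\varepsilon>0$. Our bound meets a known conditional lower bound up to a power of $\log\log n$. The main step divides the number of tensor factors of a Walsh-Hadamard transform by $m$, at a multiplicative price $O(\sqrt m)$ and an additive price that is only polynomial in $m$.**

## I. INTRODUCTION

Püschel and Moura [1] derived fast algorithms for the 16 discrete cosine and sine transforms (together, the DTTs) by decomposing their polynomial algebras in steps. At the best suited sizes, these algorithms cost $2n\log_2 n+O(n)$ operations for types 1–4 and $4n\log_3 n+O(n)$ for types 5–8.

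**Goal of this paper.** We want to know the true order of growth of the arithmetic complexity of these transforms. Our result is the following.

*Theorem 1 (Main result)* There is an absolute constant $c$ such that, for every $n\ge 4$, each of the following transforms of size $n$ can be computed exactly with
$$O\big(n\sqrt{\log n}\,(\log\log n)^c\big) \tag{1}$$
real additions, subtractions, and multiplications by constants:

i) the DFTs of types 1–4;

ii) the 16 DTTs, the four skew DTTs with parameter in $(0,1)$, and the polynomial versions of all of these;

iii) every Toeplitz matrix.

As in [1], constants and data flow are fixed in advance and are not charged. We make no claim about numerical stability or practical sizes.

**Previous work.** Shao and Johnson [2] and Alman and Rao [3] lowered the constants in front of $n\log n$. An OpenAI preprint [4] obtained $O(n(\log n)^{1-10^{-13}})$ for the DFT, and the saving in the exponent was later raised above $0.003$ [5]. These two results also charge for precomputation.

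In the model used here, the closest work is the pair of preprints [6], which we quote from the account of Tomar [7, Secs. 1.1–1.2]. For Fourier transforms of abelian groups, they give the upper bound $n(\log n)^{1/2+o(1)}$. They also give the lower bound $\Omega(n\sqrt{\log n})$, which rests on a theorem about the asymptotic spectrum of tensors that [7] treats as an assumption, called Hypothesis F. The upper bound passes to the DTTs by standard reductions.

For the transforms above, Theorem 1 replaces the factor $(\log n)^{o(1)}$ by a fixed power of $\log\log n$. Its proof uses no result of [6] or [7]. We do not reach the bound $O(n\sqrt{\log n})$, which would be optimal under Hypothesis F.

Two parts of our framework come from [4]: working with batches of convolutions by quadratic phases, and passing from tensor powers to the DFT through small primes. Other borrowed ideas are credited where they appear.

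**Organization of the paper.** Section II fixes notation. Section III restates the Walsh-Hadamard transform (WHT) as a filtering problem in a small subalgebra. Section IV constructs two building blocks, and Section V combines them into a WHT algorithm. Section VI derives Theorem 1, and Section VII concludes.

## II. BACKGROUND: FAST TRANSFORM ALGORITHMS

**Notation.** Logarithms have base 2, and $[a]=\{1,\dots,a\}$. The WHT of size $2^k$ is
$$H_k=\mathrm F_2^{\otimes k}=\big[(-1)^{y\cdot z}\big]_{y,z\in\mathbb F_2^k},\qquad \mathrm F_2=\begin{bmatrix}1&1\\1&-1\end{bmatrix}.$$

**Arithmetic cost.** Let $L(A)$ be the least number of complex additions, subtractions, and multiplications by constants that compute $s\mapsto As$. Copying, permuting, and padding with zeros are free. A complex operation takes at most six real ones, so it suffices to bound $L$.

Put $\tau(k)=L(H_k)/2^k$. Then
$$\tau(k+l)\le\tau(k)+\tau(l),\qquad \tau(k)\le k. \tag{2}$$

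We use two classical facts [8]. First, $L(A^T)\le L(A)+O(n)$ for every $n\times n$ matrix $A$. Second, an $n\times n$ Vandermonde matrix with distinct nodes, its inverse, and their transposes all cost $O(n\log^2n)$.

## III. ALGEBRAIC FORMULATION OF THE WHT

### A. A Subalgebra of Filters

Let $\mathbb F=\mathbb F_{64}$, and write $u*u'$ for the coordinatewise product of two vectors. The following standard lemma is proved in Appendix I.

*Lemma 1* For every $m\ge1$ there are a multiple $a$ of 48, with $m\le a\le48m$, and $\mathbb F$-linear codes $\mathcal C,X\subseteq\mathbb F^a$ such that

i) $\dim\mathcal C=m$, and $u*u'\in X$ for all $u,u'\in\mathcal C$;

ii) distinct words of $X$ differ in at least $a/3$ positions.

Fix $m,f\ge1$ and put $\kappa=12mf$. We index the spectrum of $H_\kappa$ by $V=\mathcal C^f\times\mathcal C^f$, which has dimension $\kappa$ over $\mathbb F_2$. Define
$$q:V\to X,\qquad q(u,u')=\sum_{1\le t\le f}u_t*u'_t .$$

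A *family* is a function $A$ from $X$ to complex matrices of a fixed size. It defines the filter
$$[A]=(\mathrm I\otimes H_\kappa^{-1})\Big(\sum_{z\in V}A(q(z))\otimes E_{zz}\Big)(\mathrm I\otimes H_\kappa), \tag{3}$$
where $E_{zz}$ is a matrix unit. This filter acts on a batch of signals of length $2^\kappa$, one for each column of $A$. The map $A\mapsto[A]$ respects sums, products, and direct sums. We write
$$\operatorname{cost}(A)=L([A])/2^\kappa .$$

One scalar filter is essentially the WHT. Choose a set $I$ of $m$ positions on which $\mathcal C$ projects bijectively, and put
$$h_0(\xi)=(-1)^{\operatorname{Tr}\sum_{v\in I}\xi_v},$$
where $\operatorname{Tr}$ is the trace to $\mathbb F_2$. The exponent of $h_0(q(u,u'))$ is a nondegenerate $\mathbb F_2$-bilinear form in $u$ and $u'$. We identify $V$ with $\mathbb F_2^{\kappa/2}\times\mathbb F_2^{\kappa/2}$ using dual bases, so that this form becomes $u\cdot u'$.

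Summing characters shows that the entry of $[h_0]$ at $((y,z),(y',z'))$ is
$$2^{-\kappa/2}(-1)^{(y+y')\cdot(z+z')}=2^{-\kappa/2}(-1)^{y\cdot z}\,(-1)^{y\cdot z'+z\cdot y'}\,(-1)^{y'\cdot z'}. \tag{4}$$
Hence $[h_0]$ equals $H_\kappa$ up to a permutation and two invertible diagonal factors.

### B. Cost Rules

*Lemma 2* Let $\sigma=2\tau(12f)+1$.

i) A constant family $A$ has cost at most $L(A)$.

ii) A scalar family that depends on only one symbol $\xi_v$ has cost at most $\sigma$.

iii) Any $w\times w$ family $A$ has cost at most $w(2\tau(\kappa)+1)+\max_\xi L(A(\xi))$.

*Proof:* For i), note that $[A]=A\otimes\mathrm I$. For iii), evaluate (3) as written.

For ii), the symbol $q(z)_v$ depends only on the $v$th symbols of the $2f$ codewords in $z$. These are given by $12f$ linear forms over $\mathbb F_2$. An invertible linear substitution in the row index of $H_\kappa$ has the same effect as a permutation of its columns. Therefore $[A]$ is permutation similar to $(H_{12f}^{-1}DH_{12f})\otimes\mathrm I$ for a diagonal $D$. ■

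We call a use of ii) a *query*. Our aim is to apply any scalar filter $h$ to a batch with $O(\sqrt a)$ queries per signal, while using the expensive rule iii) on only a small fraction of the batch.

The algorithm sums over all possible values $\eta\in X$ of $\xi$ with a constant matrix. The terms with $\eta\ne\xi$ are forced through matrices of low rank, which lets us subtract them using iii).

## IV. TWO BUILDING BLOCKS

Put $\Delta=a/48$. A *profile* is a vector $\ell\in\{-1,0,\dots,a\}^a$, and its deviation is
$$\delta(\ell)=\sum_v\ell_v-\frac{a^2-a}{2}.$$
We call $\ell$ *central* if $|\delta(\ell)|\le\Delta$, and *far* if $|\delta(\ell)|\ge8\Delta$.

A function of $\ell$ is *separable* if it has the form $\prod_v\omega_v(\ell_v)$ with nowhere vanishing $\omega_v$. Products and reciprocals of separable functions are separable.

### A. Moves

Let $\Omega$ be the set of all subsets of $[a]\times\mathbb F\times[a]$. For $x\in\Omega$, let $x_{v,c}$ be the number of its elements in the block $\{v\}\times\{c\}\times[a]$. A word $\xi\in X$ assigns two profiles to $x$:
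$$\ell(x,\xi)=(x_{v,\xi_v})_{v\in[a]},\qquad \ell'(x,\xi)=(x_{v,\xi_v}-1)_{v\in[a]}.$$

For $\eta\in X$ and $s\in[a]^a$, put $S(\eta,s)=\{(v,\eta_v,s_v):v\in[a]\}$. Given a set $\mathcal S\subseteq[a]^a$, an *$\eta$-edge* is a pair
$$x\to x'=x\cup S(\eta,s),\qquad s\in\mathcal S,\quad x\cap S(\eta,s)=\emptyset .$$
The two ends of an edge determine $\eta$ and $s$.

*Lemma 3* Let $x\to x'$ be an $\eta$-edge. If $\eta=\xi$, then $\ell(x,\xi)=\ell'(x',\xi)$. If $\eta\ne\xi$, at least one of these two profiles is far.

*Proof:* The $v$th entry of $\ell(x,\xi)-\ell'(x',\xi)$ is 0 if $\eta_v=\xi_v$, and 1 otherwise. For $\eta\neq\xi$, the two deviations therefore differ by at least $a/3=16\Delta$. ■

Call $x$ *good for $\xi$* if $\ell(x,\xi)$ is central, exactly one $\xi$-edge leaves $x$, and no other $\xi$-edge enters the head of that edge.

*Lemma 4* There is an absolute constant $\gamma>0$ such that, for a suitable $\mathcal S$ and every $\xi\in X$, at least $\gamma|\Omega|$ sets are good for $\xi$.

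*Proof:* Permuting the blocks shows that the number of good sets is the same for all $\xi$. So fix $\xi$, and put $Q=(a/2)^a$.

Call $(x,s)\in\Omega\times[a]^a$ a candidate if $x\cap S(\xi,s)=\emptyset$ and $\ell=\ell(x,\xi)$ is central. For fixed $s$, exactly $2^{-a}|\Omega|$ sets avoid $S(\xi,s)$. Among these, $\sum_v\ell_v$ is binomially distributed with parameters $a^2-a$ and $1/2$. By the central limit theorem, it lies within $a/48$ of its mean with probability at least an absolute constant $\gamma_0>0$. So there are at least $\gamma_0Q|\Omega|$ candidates.

A rival of a candidate $(x,s)$ is an $s'\ne s$ for which $S(\xi,s')$ is disjoint from $x$ or contained in $x\cup S(\xi,s)$. By the inequality of arithmetic and geometric means, the number of rivals is at most
$$\prod_v(a-\ell_v)+\prod_v(\ell_v+1)\le2\Big(\frac a2+\frac{25}{48}\Big)^a\le6Q .$$

Include each $s$ in $\mathcal S$ independently with probability $1/(12Q)$. For a given candidate, with probability at least $1/(24Q)$, its $s$ is included and no rival is. Its $x$ is then good, and distinct such candidates have distinct $x$. Taking expectations proves the claim with $\gamma=\gamma_0/24$. ■

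Fix such an $\mathcal S$. For $h:X\to\mathbb C$ and a separable $\omega$, define the $\Omega\times\Omega$ matrix $U_{h,\omega}$ by
$$U_{h,\omega}(x',x)=h(\eta)\,\omega(\ell(x,\eta))\qquad\text{for each $\eta$-edge }x\to x',$$
with all other entries zero. We call $U_{h,\omega}$ an *up move* and its transpose a *down move*. They do not depend on $\xi$.

*Lemma 5* Every move can be computed with $O(a^4|\Omega|)$ operations.

*Proof:* Put $\phi(x)=\prod_{v,c}\prod_{0\le i<x_{v,c}}\omega_v(i)$. On an $\eta$-edge we have $\phi(x')/\phi(x)=\omega(\ell(x,\eta))$. Hence
$$U_{h,\omega}=\operatorname{diag}(\phi)\,U_{h,1}\operatorname{diag}(\phi)^{-1}.$$

Identify $\Omega$ with $\mathbb F_2^\nu$, where $\nu=64a^2$. Let $A$ be the convolution on this group whose kernel is $h(\eta)$ at $S(\eta,s)$, for $\eta\in X$ and $s\in\mathcal S$, and zero elsewhere. It is symmetric and costs $O(\nu|\Omega|)$ by two ordinary fast WHTs.

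Adding $S(\eta,s)$ modulo 2 raises $|x|$ by $a$ exactly when the two sets are disjoint. Thus $U_{h,1}=\sum_iP_{i+a}AP_i$, where $P_i$ projects on the sets of size $i$. This sum and its transpose cost $O(\nu^2|\Omega|)$. ■

**Literature.** Lemma 3 follows the construction of Ruzsa-Szemerédi graphs from codes and level sets in [9]. The random thinning in Lemma 4 is modeled on Talagrand's random monotone functions [10]. Lemma 5 uses the ranking idea of fast subset convolution [11].

### B. Cauchy Matrices

Let $P=[a]\times\{0,\dots,a\}$ be a set of *slots*, and put $d=|P|/2-\Delta$. Then $a^2/2\le d\le a^2$. The $2d$ pairs $(e,i)\in\{+,-\}\times[d]$ are called *ports*.

A profile $\ell$ splits the slots into
$$D^+=\{(v,i)\in P:i\le\ell_v\},\qquad D^-=P\setminus D^+,$$
whose sizes are
$$|D^\pm|=d+\Delta\pm\delta(\ell). \tag{5}$$

Choose pairwise distinct numbers $\alpha_p$, $p\in P$, and $\beta_1,\dots,\beta_d$. Define the $|P|\times2d$ matrix $B=B(\ell)$ by
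$$B_{p,(e,i)}=\begin{cases}1/(\alpha_p-\beta_i),&p\in D^e,\\0,&\text{otherwise.}\end{cases}$$

**Central profiles.** Put
$$\Pi(t)=\prod_{i\in[d]}(t-\beta_i),\qquad \Lambda^e(t)=\prod_{p\in D^e}(t-\alpha_p),\qquad \Lambda^e_p=\prod_{p'\in D^e\setminus\{p\}}(\alpha_p-\alpha_{p'}).$$
For fixed $e,i,p$, both $\Lambda^e(\beta_i)$ and $\Lambda^e_p$ are separable functions of $\ell$.

If $\ell$ is central, then $|D^e|\ge d$ by (5). The rational function
$$\frac{\Pi(t)}{\Lambda^e(t)(t-\beta_i)(t-\beta_{i'})}$$
then has degree at most $-2$, so its residues sum to zero. This gives
$$\sum_{p\in D^e}\frac{\Pi(\alpha_p)/\Lambda_p^e}{(\alpha_p-\beta_i)(\alpha_p-\beta_{i'})}=\begin{cases}-\Pi'(\beta_i)/\Lambda^e(\beta_i),&i=i',\\0,&i\ne i'.\end{cases} \tag{6}$$

So $B$ can be undone by $B^T$ and two diagonal matrices. However, the weight needed at slot $p$ is not separable, because its formula depends on which of $D^\pm$ contains $p$. We split it into separable factors with the help of a counter.

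A *register* is an index consisting of a port or a slot, together with a counter $b\in\{0,\dots,J-1\}$. The value of $J$ is chosen in Section V. The matrix $B$ leaves the counter unchanged. Let $Y=Y(\ell)$ be the permutation that increases $b$ by one modulo $J$ at slots in $D^+$ and fixes it at slots in $D^-$.

With $\rho_p=\Lambda_p^-/\Lambda_p^+$, define
$$W_0=\operatorname{diag}_{e,i,b}\Big(-\frac{\Lambda^e(\beta_i)}{\Pi'(\beta_i)}\Big),\qquad W_1=\operatorname{diag}_{p,b}\Big(\frac{\Pi(\alpha_p)}{\Lambda_p^-}\rho_p^{-b}\Big),\qquad W_2=\operatorname{diag}_{p,b}(\rho_p^{\,b}).$$
Every diagonal entry of these matrices is a separable function of $\ell$.

*Lemma 6* The matrix $B^TY^{-1}W_2YW_1B$ preserves the counter. If $\ell$ is central, it equals $W_0^{-1}$ on the registers with $b\ne J-1$.

*Proof:* The matrix $Y^{-1}W_2YW_1$ is diagonal. For $b\ne J-1$ and $p\in D^e$, its entry is $\Pi(\alpha_p)/\Lambda_p^e$. Now apply (6). ■

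**Far profiles.** If $\ell$ is far, then (5) gives $\operatorname{rank}B\le r$, where $r=2d-7\Delta$. There are finitely many profiles, so generic constant matrices $\iota$ of size $2d\times r$ and $\pi$ of size $r\times|P|$ satisfy
$$\operatorname{rank}(B\iota)=\operatorname{rank}(\pi B)=\operatorname{rank}B$$
for all far $\ell$ at once.

For a far $\ell$, take a rank factorization $B=B_1B_2$. Let $\varphi(\ell)$ be a right inverse of $B_2\iota$ times a left inverse of $\pi B_1$. Then $B\iota\varphi\pi B=B$. For all other profiles, let $\varphi(\ell)$ be the $r\times r$ zero matrix. For any $j\geq1$ we obtain
$$\widetilde B:=B^{\otimes j}-B^{\otimes j}\,\iota^{\otimes j}\,\varphi^{\otimes j}\,\pi^{\otimes j}\,B^{\otimes j}=\begin{cases}0,&\ell\text{ far},\\B^{\otimes j},&\text{otherwise.}\end{cases} \tag{7}$$

## V. WHT ALGORITHM

### A. Derivation

Let $\lambda$ be a positive integer, to be fixed later, and put $j=\lambda a$ and $J=6j$. A *bank* consists of $j$ registers. We index a batch by a set $x\in\Omega$ and three banks, all of whose registers initially hold ports. The batch size is
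$$w_0=|\Omega|(2dJ)^{3j},\qquad \log w_0=O_\lambda(a^2).$$

For $h:X\to\mathbb C$, let $M_h$ be the $w_0\times w_0$ family obtained by performing the steps of Table I from top to bottom. In the table, $Y$ and the $W_i$ act on each of the $j$ registers of the bank.

TABLE I: THE NINE STEPS OF $M_h$.

| step | type | bank 1 | bank 2 | bank 3 |
|---|---|---|---|---|
| 1 | local, profile $\ell(x,\xi)$ | $\widetilde B$ | | |
| 2 | up move, with $h$ | $W_1$ | | $W_0$ |
| 3 | local, profile $\ell'(x,\xi)$ | $Y$ | $\widetilde B$ | |
| 4 | down move | $W_2$ | $W_1$ | |
| 5 | local, profile $\ell(x,\xi)$ | $\widetilde B^TY^{-1}$ | $Y$ | $\widetilde B$ |
| 6 | up move | $W_0$ | $W_2$ | $W_1$ |
| 7 | local, profile $\ell'(x,\xi)$ | | $\widetilde B^TY^{-1}$ | $Y$ |
| 8 | down move | | $W_0$ | $W_2$ |
| 9 | local, profile $\ell(x,\xi)$ | | | $\widetilde B^TY^{-1}$ |

A local step keeps the current $x$ and applies the listed matrices for the stated profile.

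A move keeps the registers. For each value of the registers, the product of the listed diagonal entries is a separable function $\omega$. Step 2 applies $U_{h,\omega}$ to the index $x$, step 6 applies $U_{1,\omega}$, and steps 4 and 8 apply $U_{1,\omega}^T$. The moves are thus constant families.

*Lemma 7* For every $\xi\in X$, we have $M_h(\xi)=h(\xi)M_1(\xi)$. Moreover, for at least $\gamma w_0/2$ indices, both the row and the column of $\mathrm I-M_1(\xi)$ are zero.

*Proof:* Expand $M_h(\xi)$ as a sum over walks in $\Omega$ that go up, down, up, and down along edges. Every local step contains $\widetilde B$ or $\widetilde B^T$, so by (7) it vanishes at far profiles. Each move lies between two local steps, which use $\ell$ at the tail of the edge and $\ell'$ at its head. By Lemma 3, only walks made of $\xi$-edges contribute. This proves the first claim.

Now let $x$ be good for $\xi$, with $\xi$-edge $x\to x'$. The only contributing walk that starts or ends at $x$ is $x,x',x,x',x$. Along it, all nine steps use the same central profile. Each register therefore undergoes $B^TY^{-1}W_2YW_1B$, followed or preceded by $W_0$.

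By Lemma 6, this preserves the counters and is the identity when no counter equals $J-1$. The fraction of counter values with this property is $(1-1/J)^{3j}\ge1/2$. Lemma 4 completes the proof. ■

*Lemma 8* There is a constant $C_\lambda$, depending only on $\lambda$, such that
$$\operatorname{cost}(M_h)\le w_0\Big(C_\lambda\big(\sqrt a\,\sigma+a^4\big)+12\exp(-\lambda/32)\,\tau(\kappa)\Big).$$

*Proof:* We have $1/(48a)\le\Delta/d\le1/(24a)$. So every intermediate batch has size at most $(1+\Delta/d)^{3j}w_0=O_\lambda(w_0)$. By Lemma 5 and Lemma 2, i), the four moves cost $O_\lambda(a^4w_0)$.

*Queries.* Consider applying $B$ to one register. We multiply the constant Cauchy matrix $[1/(\alpha_p-\beta_i)]$ with each half of the input, which takes $O(a^2)$ operations per output. At each slot $p=(v,i)$, we then choose between the two results $y^+$ and $y^-$ by forming
$$y^-+g\cdot(y^+-y^-),$$
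where $g$ is the indicator of $i\le\ell_v$. For fixed $x$, this indicator depends only on $\xi_v$, so one query suffices.

If $g$ is the same for all values of $\xi_v$, no query is needed. Hence the number of slots that need one is at most
$$\sum_v\big(\max_cx_{v,c}-\min_cx_{v,c}\big)\le\sum_{v,c}|x_{v,c}-a/2| .$$
For uniform $x\in\Omega$, each $x_{v,c}$ has mean $a/2$ and variance $a/4$. The right side therefore has mean at most $32a^{3/2}\le32|P|/\sqrt a$.

The same count holds for $B^T$, where we first split each input $y$ into $gy$ and $y-gy$. It also holds for $Y^{\pm1}$, each of whose outputs is a choice between two inputs. So applying any of these matrices to one register, across the whole batch, costs $O_\lambda(w_0(a^2+\sigma/\sqrt a))$. Table I and (7) contain $O(j)$ such applications, for a total of $O_\lambda(w_0(a^3+\sqrt a\,\sigma))$.

*Low rank terms.* The constant matrices $\iota^{\otimes j}$ and $\pi^{\otimes j}$ and their transposes are applied one factor at a time, at cost $O_\lambda(a^3w_0)$.

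There remain six occurrences of $\varphi^{\otimes j}$ or its transpose. At each of them, the registers of one bank have size $rJ$, and those of the other two banks have size at most $|P|J$. The batch at that point has size at most
$$\Big(1-\frac{7\Delta}{2d}\Big)^j\Big(1+\frac\Delta d\Big)^{2j}w_0\le\exp\Big(-\frac{3j\Delta}{2d}\Big)w_0\le\exp(-\lambda/32)\,w_0 .$$
For fixed $\xi$, applying the tensor power one factor at a time takes $O_\lambda(a^3w_0)$ operations. Lemma 2, iii), now gives the stated bound. ■

### B. Completion

The family $M_h$ acts correctly on a constant fraction of the indices, but which ones depends on $\xi$. We make the remainder small by repetition and then treat it directly.

Let $R\ge1$ and $w=w_0^R$, and put $E=(\mathrm I-M_1)^{\otimes R}$. By Lemma 7 and telescoping,
$$h\,(\mathrm I-E)=\sum_{1\le t\le R}(\mathrm I-M_1)^{\otimes(t-1)}\otimes M_h\otimes\mathrm I^{\otimes(R-t)}. \tag{8}$$
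Further,
$$h\,\mathrm I_w=h\,(\mathrm I-E)(\mathrm I+E)+hE^2. \tag{9}$$

By Lemma 7, the nonzero entries of $E(\xi)$ lie in $Z_\xi\times Z_\xi$ for a set $Z_\xi$ of size $u=\lfloor(1-\gamma/2)^Rw\rfloor$. Let $G$ be a constant $u\times w$ Vandermonde matrix with a distinct node for each column. Its restriction $G_\xi$ to the columns in $Z_\xi$ is invertible. Since $G_\xi^T(G_\xi G_\xi^T)^{-1}G_\xi=\mathrm I_u$, we get
$$hE^2=E\,G^T\cdot h(\xi)(G_\xi G_\xi^T)^{-1}\cdot G\,E. \tag{10}$$
These three identities give the algorithm.

*Theorem 2 (Batched filtering)* There is an absolute constant $C_0$ with the following property. For all $m,f\ge1$ there is a $w\le2^{C_0m^2}$ such that every $h:X\to\mathbb C$ satisfies
$$\operatorname{cost}(h\,\mathrm I_w)\le w\Big(C_0\big(\sqrt m\,\sigma+m^4\big)+\tfrac18\tau(\kappa)\Big).$$

*Proof:* Equations (8)–(10) apply $M_h$ or $M_1$ along one of the $R$ tensor factors at most $4R^2$ times. Each application consists of $w/w_0$ copies and is bounded by Lemma 8. The sums take $O(R^2w)$ further operations.

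The matrices $G$ and $G^T$ cost $O(w\log^2w)=O_{R,\lambda}(a^4w)$. For fixed $\xi$, so does the middle factor of (10). By Lemma 2, iii), this factor has cost at most $2u\,\tau(\kappa)+O_{R,\lambda}(a^4w)$ as a family.

Altogether, the coefficient of $w\,\tau(\kappa)$ is at most
$$2(1-\gamma/2)^R+48R^2\exp(-\lambda/32).$$
Since $\gamma$ is absolute, we can choose first $R$ and then $\lambda$ so that each summand is at most $1/16$. Both choices are absolute constants. The claim follows from $a\le48m$. ■

**Literature.** Splitting a transform into a cheap part and a part of low rank is also the idea behind [3]. Here the low rank part is handled by a recursive call.

### C. Analysis

*Theorem 3 (Cost of the WHT)* There is an absolute constant $c_1$ such that $\tau(k)=O(\sqrt k\,(\log k)^{c_1})$ for $k\ge2$.

*Proof:* Assume $f\ge C_0m$, so that $w\le2^\kappa$. Each of the two factors in
$$H_{2\kappa}=(H_\kappa\otimes\mathrm I)(\mathrm I\otimes H_\kappa)$$
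consists of $2^\kappa$ copies of $H_\kappa$. We arrange these in at most $2\cdot2^\kappa/w$ batches of size $w$, padding with zeros, and apply Theorem 2 to $h_0$. By (4),
$$\tau(24mf)\le4C_0\Big(\sqrt m\,\big(2\tau(12f)+1\big)+m^4\Big)+\tfrac12\tau(12mf)+8 . \tag{11}$$

For large $k$, choose $m=\lfloor k^{1/8}\rfloor$ and $f=\lfloor k/(24m)\rfloor$. Then
$$f\ge C_0m,\qquad 12f\le k^{7/8},\qquad m^4\le\sqrt k ,$$
and (2) gives $\tau(k)\le\tau(24mf)+24m$.

For real $K\ge1$, put
$$\mu(K)=\max_{1\le k\le K}\frac{\tau(k)+1}{\sqrt k}\ge1 .$$
Divide (11) by $\sqrt k$ and take the maximum over $k\le K$, absorbing the finitely many small $k$ in the constant. This gives, for an absolute $C_1$,
$$\mu(K)\le C_1\,\mu(K^{7/8})+\tfrac12\mu(K).$$
Hence $\mu(K)\le2C_1\,\mu(K^{7/8})$. After $O(\log\log K)$ iterations the argument is below 2, so $\mu(K)=O((\log K)^{c_1})$. ■

## VI. DFT AND DTT ALGORITHMS

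The reduction in Sections VI-A and VI-B follows the plan of [4]. We allow six copies of each small DFT, which shortens the argument.

### A. Layers

A *layer* is a matrix $\mathrm F_2\oplus\dots\oplus\mathrm F_2\oplus\mathrm I$ multiplied on both sides by invertible monomial matrices. Either kind of summand may be absent. The inverse of a layer is a layer.

Up to monomial factors, a tensor product of $t$ layers is a direct sum of matrices $H_i$ with $i\le t$. By Theorem 3, it costs
$$O(\sqrt t\,(\log t)^{c_1})\quad\text{operations per entry.} \tag{12}$$

We also need Bluestein's identity [12]
$$\zeta^{2k\ell}=\zeta^{k^2}\,\zeta^{-(k-\ell)^2}\,\zeta^{\ell^2}. \tag{13}$$
It writes any matrix $[z^{k\ell}]$ with $z\ne0$ as $DTD$, where $D$ is diagonal and $T$ is Toeplitz.

*Lemma 9* For $p\ge2$, the matrix $\mathrm I_6\otimes\mathrm{DFT}_p$ is a product of $O(\log p)$ layers.

*Proof:* We have
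$$\mathrm F_2\operatorname{diag}(3,1)\,\mathrm F_2\operatorname{diag}(1,2)\,\mathrm F_2=\begin{bmatrix}8&0\\10&-6\end{bmatrix}.$$
After diagonal scaling, it follows that any set of updates $y_i\leftarrow y_i+c_ix_i$ on disjoint pairs of coordinates takes three layers.

Let $A$ be one of $\pm\mathrm{DFT}_p^{\pm1}$, and write $A=DTD$ by (13). Then $T$ is the upper left block of a circulant $K$ whose size $Q$ is a 2-power with $2p\le Q<4p$. The coefficient of the shift by $Q/2$ does not affect $T$, so we can choose it to make $K$ invertible. By the radix-2 FFT, $K^{\pm1}$ are products of $O(\log p)$ layers.

Among the $6p$ coordinates, take disjoint blocks $x,y,z$ of lengths $p,p,Q$. Let a bar denote the first $p$ entries of a vector. Perform
$$\bar z\leftarrow\bar z+Dx,\qquad y\leftarrow y+D\,\overline{Kz},\qquad \bar z\leftarrow\bar z-Dx,\qquad y\leftarrow y-D\,\overline{Kz}.$$
In the second and fourth update, we apply $K$ to $z$, add, and apply $K^{-1}$. For every initial $z$, these $O(\log p)$ layers restore $z$ and perform $y\leftarrow y+Ax$.

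Now take $A=\mathrm{DFT}_p$. The three updates
$$y\leftarrow y+Ax,\qquad x\leftarrow x-A^{-1}y,\qquad y\leftarrow y+Ax$$
map $(x,y)$ to $(-A^{-1}y,Ax)$. Since $A^{-1}$ is a monomial matrix times $A$, this is $A\oplus A$ up to a monomial factor. We repeat the construction for three disjoint pairs of blocks. ■

### B. Simultaneous Derivation

*Proof of Theorem 1:* We may assume that $n$ is large. Let $N=p_1\cdots p_t$ be the product of the first $t$ primes, where $t$ is maximal with $N^2\le2n$. Then $t=O(\log n)$, $\log p_{t+1}=O(\log t)$, and $6^t\le N$.

By the prime-factor FFT [13], $\mathrm I_{6^t}\otimes\mathrm{DFT}_N$ equals $\bigotimes_i(\mathrm I_6\otimes\mathrm{DFT}_{p_i})$ up to permutations. We apply Lemma 9 to each factor, padding with identity layers to a common number. By (12), a batch of $6^t$ copies of $\mathrm{DFT}_N$ costs $O(\sqrt t\,(\log t)^{c_1+1})$ per entry.

Choose $M=2^eN^2$ with $2n\le M<4n$. By the maximality of $t$, we have $e=O(\log t)$. The Cooley-Tukey factorization [1, (27)] splits $\mathrm{DFT}_M$ into twiddle factors, one stage of $\mathrm{DFT}_{2^e}$'s, and two stages of $M/N\ge6^t$ copies of $\mathrm{DFT}_N$. We group these copies in batches of $6^t$, which at most doubles their number. So $\mathrm{DFT}_M$ has cost (1).

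An $n\times n$ Toeplitz matrix is a block of a circulant of size $M$, which proves iii). By (13), every $n\times n$ matrix $[z^{k\ell}]$ with $z\neq0$ has cost (1). The DFTs of types 1–4 are diagonal scalings of such a matrix, which proves i).

The entries of each DTT are the cosines, or the sines, of angles $(k+k_0)(\ell+\ell_0)\theta$ with constants $k_0,\ell_0,\theta$ [1, Table IV]. The same holds for the skew DTTs, up to the order and signs of the rows [1, Table V and Lemma 1]. By Euler's formula, each is a sum of two diagonally scaled matrices $[z^{k\ell}]$. The polynomial versions differ from them by an invertible diagonal factor. This proves ii). ■

### C. Analysis

**Lower bound.** The DTTs are not asymptotically easier than the DFT.

*Lemma 10* Each of the 16 DTTs satisfies $L(\mathrm{DFT}_{\lfloor n/5\rfloor})\le2L(\mathrm{DTT}_n)+O(n)$.

*Proof:* Put $s=\lfloor n/5\rfloor$. In the polynomial algebra of the DTT, with Chebyshev basis $(C_\ell)$, consider multiplication by $\sum_{0<k<2s}2g_kT_k$. Its matrix is $\mathrm{DTT}_n^{-1}D\,\mathrm{DTT}_n$ for a diagonal $D$. The inverse of a DTT is its transpose up to diagonal factors [14], so this matrix costs at most $2L(\mathrm{DTT}_n)+O(n)$.

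We have $2T_kC_\ell=C_{\ell-k}+C_{\ell+k}$ [1, (104)]. The entry in row $i$ and column $\ell$ is therefore $g_{i-\ell}$ whenever $2s\le\ell<3s\le i<4s$. This block is an arbitrary $s\times s$ Toeplitz matrix, and (13) applies. ■

Under Hypothesis F, the lower bound of [6] thus shows that each DTT needs $\Omega(n\sqrt{\log n})$ operations. In that case, Theorem 1 is optimal up to the factor $(\log\log n)^c$.

**Further comments.** By Gaussian elimination, any fixed complex square matrix is a product of boundedly many layers and diagonal matrices. By (12), its Kronecker powers of size $n$ also have cost (1). Over $\mathbb C$, this sharpens the bound $O_\varepsilon(n(\log n)^{1/2+\varepsilon})$ in [7, Theorem E(a)].

## VII. CONCLUSIONS

The DFT and all 16 DTTs can be computed at every size with $n\sqrt{\log n}\,(\log\log n)^{O(1)}$ operations. The bound rests on two features of Theorem 2. Its multiplier is $O(\sqrt m)$ with an absolute constant. Its overhead, and the logarithm of its batch size, are polynomial in $m$. Together these allow a recursion of depth $O(\log\log\log n)$.

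The remaining power of $\log\log n$ comes from the constant lost at each level of this recursion and from the $O(\log p)$ layers in Lemma 9. Whether $O(n\sqrt{\log n})$ operations suffice remains open.

## REFERENCES

[1] M. Püschel and J. M. F. Moura, "Algebraic signal processing theory: Cooley-Tukey type algorithms for DCTs and DSTs," arXiv:cs/0702025.

[2] X. Shao and S. G. Johnson, "Type-II/III DCT/DST algorithms with reduced number of arithmetic operations," arXiv:cs/0703150.

[3] J. Alman and K. Rao, "Faster Walsh-Hadamard and discrete Fourier transforms from matrix non-rigidity," arXiv:2211.06459.

[4] OpenAI, "An explicit power saving for the exact discrete Fourier transform," preprint, github.com/openai/math, 2026.

[5] Z. Yao and S. Liu, "A numerical refinement of an exact discrete Fourier transform bound," arXiv:2611.01257.

[6] OpenAI, "Euclidean geometry in the asymptotic spectrum of tensors," and its companion preprint on Fourier circuits; references [78] and [81] of [7].

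[7] T. S. Tomar, "Lower bounds for inner product and Kronecker powers: composite moduli, threshold gates, and linear circuits of every depth," arXiv:2612.00720.

[8] P. Bürgisser, M. Clausen, and M. A. Shokrollahi, *Algebraic Complexity Theory*, Springer, 1997.

[9] E. Fischer, E. Lehman, I. Newman, S. Raskhodnikova, R. Rubinfeld, and A. Samorodnitsky, "Monotonicity testing over general poset domains," *Proc. STOC*, 2002.

[10] M. Talagrand, "How much are increasing sets positively correlated?" *Combinatorica*, vol. 16, 1996.

[11] A. Björklund, T. Husfeldt, P. Kaski, and M. Koivisto, "Fourier meets Möbius: fast subset convolution," *Proc. STOC*, 2007.

[12] L. I. Bluestein, "A linear filtering approach to the computation of discrete Fourier transform," *IEEE Trans. Audio Electroacoust.*, vol. 18, 1970.

[13] I. J. Good, "The interaction algorithm and practical Fourier analysis," *J. Roy. Statist. Soc. B*, vol. 20, 1958.

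[14] V. Britanak, P. C. Yip, and K. R. Rao, *Discrete Cosine and Sine Transforms*, Academic Press, 2006.

[15] D. V. Chudnovsky and G. V. Chudnovsky, "Algebraic complexities and algebraic curves over finite fields," *J. Complexity*, vol. 4, 1988.

[16] A. Garcia and H. Stichtenoth, "On the asymptotic behaviour of some towers of function fields over finite fields," *J. Number Theory*, vol. 61, 1996.

## APPENDIX I: CODES FROM ALGEBRAIC CURVES

Codes that behave well under coordinatewise products go back to [15]. We use the following result of Garcia and Stichtenoth [16]: for every $i\ge1$, there is a function field over $\mathbb F_{64}$ of genus at most $8^i$ with at least $7\cdot8^i$ rational places.

*Proof of Lemma 1:* Let $g=8^i$, where $i\ge1$ is minimal with $g\ge m$. Put $a=6g$. Then $48\mid a$ and $m\le a\le48m$. Choose distinct rational places $P_0,P_1,\dots,P_a$ of the $i$th field, and evaluate functions at $P_1,\dots,P_a$.

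Let $X$ be the image of the Riemann-Roch space $\mathcal L(4gP_0)$. A nonzero function in this space has at most $4g=2a/3$ zeros. So evaluation is injective, and ii) holds.

By the Riemann-Roch theorem, $\dim\mathcal L(2gP_0)\ge g+1$. Let $\mathcal C$ be the image of an $m$-dimensional subspace of it. Products of two functions in $\mathcal L(2gP_0)$ lie in $\mathcal L(4gP_0)$, which gives i). ■
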